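# On the Lower Tail of the Supremum of Gaussian Fields and of γ-reflected Processes

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine the lower tail $\mathbb P(\sup X\le u)$ of an arbitrary centred Gaussian field, up to universal constant factors in the exponent and in the level. It is governed by a single shift combined with a small ball probability, and hence by a chaining functional of the covariance. For stationary fields this gives a formula valid for every spectral measure. We also obtain the lower tail exponent for the supremum of the $\gamma$-reflected fractional Brownian motion, and its exact asymptotics as $\gamma\uparrow1$, which change form at $H=1/2$.

## 1 Introduction

Let $\{X_H(t),t\ge0\}$ be a standard fractional Brownian motion (fBm) with Hurst index $H\in(0,1)$, and fix $c>0$ and $\gamma\in[0,1)$. The $\gamma$-reflected process
$$W_\gamma(t)=X_H(t)-ct-\gamma\inf_{s\in[0,t]}(X_H(s)-cs),\qquad t\ge0,$$
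models the loss of an insurer who pays tax at rate $\gamma$ whenever the surplus is at a record high. The ruin probability with reserve $u$ and horizon $T\in(0,\infty]$ is $\psi_{\gamma,T}(u)=\mathbb P(\sup_{t\le T}W_\gamma(t)>u)$. For $H=1/2$ it satisfies the tax identity (Albrecher, Renaud and Zhou (2008))
$$1-\psi_{\gamma,\infty}(u)=(1-\psi_{0,\infty}(u))^{1/(1-\gamma)}.\tag{1.1}$$
For general $H$, Hashorva, Ji and Piterbarg (2013) found the limit of $\psi_{\gamma,T}(u)/\psi_{0,T}(u)$ as $u\to\infty$. Dębicki, Hashorva and Liu (2017) extended this to other Gaussian inputs. These are the counterparts of (1.1) for large reserves. We know of no counterpart for small reserves, where survival is the rare event.

This reflects a gap in the general theory. The supremum of a Gaussian field is understood near its median through the Fernique–Talagrand theorem, and above the median through the Borell–TIS inequality. Kuelbs and Li (1993) tied $\mathbb P(\sup|X|\le\varepsilon)$ to metric entropy. The lower tail $\mathbb P(\sup X\le u)$ has been studied since Slepian (1962), but to our knowledge it has no comparable characterization. Li and Shao (2004) gave general upper and lower bounds, which match in important examples. For stationary processes, Dembo and Mukherjee (2017), Feldheim, Feldheim and Nitzan (2021), and Feldheim, Feldheim and Mukherjee (2021) obtained precise results under conditions on the covariance or the spectral measure. See Aurzada and Simon (2015) for a survey.

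Our main result, Theorem 2.1, characterizes the lower tail of every Gaussian field below every barrier. A standard way to bound this probability from below is to shift the field and confine it to a symmetric strip. We show that this strategy is always optimal up to constants. For stationary fields, Theorem 2.2 shows that the strip can be taken of constant width.

For the $\gamma$-reflected process we identify an asymptotically optimal shift and obtain the following small reserve version of (1.1).

**Theorem 1.1.** *For any $H\in(0,1)$, $\gamma\in[0,1)$ and $T\in(0,\infty]$, the limit*
$$\varrho(H,\gamma)=\lim_{u\downarrow0}\frac{\log(1-\psi_{\gamma,T}(u))}{\log(1-\psi_{0,T}(u))}\in[1,\infty)$$
*exists and depends on neither $c$ nor $T$. As $\gamma\uparrow1$, with explicit constants $K_H\in(0,\infty)$,*
$$\varrho(H,\gamma)\sim K_H\begin{cases}(1-\gamma)^{-2/(1+2H)},&H<1/2,\\ (1-\gamma)^{-1},&H=1/2,\\ (1-\gamma)^{-(2-2H)}\log\frac1{1-\gamma},&H>1/2.\end{cases}$$

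For $\gamma=0$ the lower tail exponent is due to Molchan (1999). Mönch (2026) found exact asymptotics for driftless fBm with $H<1/2$. All our results are on the logarithmic scale, and we do not find $\varrho(H,\gamma)$ in closed form for fixed $\gamma>0$ and $H\ne1/2$.

Section 2 states the results and Section 3 proves them. The known theorems that we use are collected in the Appendix.

## 2 Main Results

We begin with general fields. Let $\{X(t),t\in\mathbb T\}$ be a centred Gaussian field on a countable set, with positive variances. Continuous fields are covered by passing to a dense subset. Let $\mathcal G$ be the closed linear span of the field in $L^2$, with norm $\|\cdot\|$. For $\xi\in\mathcal G$ put $h_\xi(t)=\mathbb E(\xi X(t))$. For a barrier $b:\mathbb T\to\mathbb R$ define
$$\mathcal L(b)=-\log\mathbb P\big(X(t)\le b(t)\ \forall t\big),$$
$$\mathcal S(b)=\inf_{\xi\in\mathcal G}\Big\{\tfrac12\|\xi\|^2-\log\mathbb P\big(|X(t)|\le b(t)+h_\xi(t)\ \forall t\big)\Big\}.$$
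For $V\subset\mathcal G$ and $p\ge1$ let
$$\mathcal C_p(V)=\inf\ \sup_{v\in V}\ \sum_{n\ge0}(2^np)^{1/2}\operatorname{dist}(v,V_n),$$
where the infimum is over sets $V_n\subset\mathcal G$ with $\log|V_n|\le2^np$. Writing $\operatorname{aconv}$ for the absolutely convex hull, set
$$\Lambda(b)=\inf\Big\{p\ge1:\ \exists\,\xi\in\mathcal G,\ \|\xi\|^2\le p,\ \ b+h_\xi>0,\ \ \mathcal C_p\Big(\operatorname{aconv}\Big\{\tfrac{X(t)}{b(t)+h_\xi(t)}\Big\}\Big)\le1\Big\}.$$
No probability enters $\Lambda(b)$. It depends only on $b$ and on the Hilbert space geometry of the covariance.

**Theorem 2.1.** *There are universal constants $A,C$ such that, for every field $X$ and barrier $b$ as above:*

*i) $\mathcal L(b)\le\mathcal S(b)$ and $\mathcal S(\sqrt2\,b)\le2\mathcal L(b)$;*

*ii) $\mathcal L(Ab)\le C\Lambda(b)$ and $\Lambda(Ab)\le C(1+\mathcal L(b))$.*

*In particular, $\mathcal L(0)\le\mathcal S(0)\le2\mathcal L(0)$, and $\mathcal L(0)$ and $\Lambda(0)$ agree up to universal factors.*

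**Remark.** The first inequality in i) is classical. The second is proved by a dimension-free Gaussian version of the argument of Milman and Pajor (2000), who showed that $|K\cap(-K)|\ge2^{-n}|K|$ for centred convex bodies in $\mathbb R^n$. The correlation inequality of Nakamura and Tsuji (2025) for centred convex sets is closely related, but we do not use it. Part ii) combines i) with the Kuelbs–Li covering argument, entropy duality and the majorizing measure theorem.

Next, let $X$ be a non-zero centred stationary Gaussian field on $\mathbb R^d$ with continuous paths. With $Q_T=[0,T]^d$, put
$$\mathcal L_T(u)=-\log\mathbb P\Big(\sup_{Q_T}X\le u\Big),\qquad\varphi_T(\lambda)=-\log\mathbb P\Big(\sup_{Q_T}|X|\le\lambda\Big),$$
$$\mathrm{Cap}_T=\inf\{\|\xi\|^2:h_\xi\ge1\text{ on }Q_T\},\qquad I_T(u)=\inf_{\lambda>0}\Big\{\tfrac12(\lambda-u)_+^2\,\mathrm{Cap}_T+\varphi_T(\lambda)\Big\},$$
with the convention $0\cdot\infty=0$.

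**Theorem 2.2.** *For all $T>0$ and $u\in\mathbb R$,*
$$\mathcal L_T(u)\le I_T(u),\qquad I_T(2^{d+1/2}u)\le2\cdot4^d\,\mathcal L_{3T}(u).$$
*In particular, $\mathcal L_T(0)\le I_T(0)\le2\cdot4^d\mathcal L_{3T}(0)$.*

The spectral measure may be singular, have atoms or have a gap, and the correlations may change sign. We illustrate the theorem with a spectral density that vanishes at the origin.

**Corollary 2.3.** *Suppose that $X$ has a spectral density comparable to $|\omega|^a(1+|\omega|)^{-a-d-2H}$ on $\mathbb R^d$, with $a\ge0$ and $H\in(0,1)$. Then $\mathcal L_T(0)\asymp T^{d+ad/(d+2H)}$ as $T\to\infty$.*

We now return to $W_\gamma$.

**Theorem 2.4.** *For $H\in(0,1)$ and $\gamma\in[0,1)$ there is $\theta(H,\gamma)\in[1-H,\infty)$, with $\theta(H,0)=1-H$, such that for all $c>0$ and $T\in(0,\infty]$*
$$1-\psi_{\gamma,T}(u)=u^{\theta(H,\gamma)/H+o(1)}\quad\text{as }u\downarrow0.$$

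The last result involves the two constants
$$v_H=\frac{2\Gamma(2H)\Gamma(1-H)}{\Gamma(1+H)},\qquad k_H=-\lim_{\varepsilon\downarrow0}\varepsilon^{1/H}\log\mathbb P\Big(\sup_{[0,1]}|X_H|\le\varepsilon\Big).$$

**Theorem 2.5.** *As $\gamma\uparrow1$,*
$$\theta(H,\gamma)\sim\begin{cases}\dfrac{1+2H}{2v_H}\Big(\dfrac{k_Hv_H}{H}\Big)^{\frac{2H}{1+2H}}\Big(\dfrac2{1-\gamma}\Big)^{\frac2{1+2H}},&H<1/2,\\[3mm] \dfrac{2H-1}{v_H}\Big(\dfrac{1-H}{1-\gamma}\Big)^{2-2H}\log\dfrac1{1-\gamma},&H>1/2.\end{cases}$$

**Example.** For $H=1/2$ we have $\psi_{0,\infty}(u)=e^{-2cu}$. Hence (1.1) gives $\theta(1/2,\gamma)=1/(2(1-\gamma))$.

## 3 Proofs

We write $\Phi=1-\Psi$ for the standard normal distribution function and $N(K,K')$ for the least number of translates of $K'$ that cover $K$. The constant $C$ may vary between occurrences. Labels (A1)–(A12) refer to the Appendix.

**Proof of Theorem 1.1.** Theorem 2.4 gives $\varrho(H,\gamma)=\theta(H,\gamma)/(1-H)$. Now apply Theorem 2.5 and the Example. $\square$

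**Proof of Theorem 2.1 i).** The event $\{|X+h_\xi|\le b+h_\xi\}$ is contained in $\{X\le b\}$. So (A2) gives $\mathcal L(b)\le\mathcal S(b)$.

Now assume $\mathcal L(b)<\infty$. We construct $\xi\in\mathcal G$ such that
$$\tfrac12\|\xi\|^2-\log\mathbb P\big(|X(t)|\le w(t)\ \forall t\big)\le2\mathcal L(b),\qquad w=\sqrt2\,b+h_\xi.\tag{3.1}$$

*Step 1.* Let $\mathbb T$ be finite. Write $X(t)=\langle v_t,G\rangle$, where the $v_t$ span $\mathbb R^n$ and $G$ has the standard Gaussian law $\mu$. Take independent copies $G_1,G_2$ of $G$. Then $G_\pm=(G_1\pm G_2)/\sqrt2$ are also independent with law $\mu$. The inequalities $\langle v_t,G_i\rangle\le b(t)$, $i=1,2$, hold together exactly when
$$|\langle v_t,G_-\rangle|\le\sqrt2\,b(t)-\langle v_t,G_+\rangle.$$
Therefore the function
$$\pi(x)=\mathbb P\big(|X(t)|\le\sqrt2\,b(t)-\langle v_t,x\rangle\ \forall t\big)$$
has integral $q:=\int\pi\,d\mu=e^{-2\mathcal L(b)}$. It is log-concave by (A6).

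Let $m$ be the mean of the probability measure $\nu=q^{-1}\pi\mu$. Two applications of Jensen's inequality give
$$e^{|m|^2/2}=\int e^{\langle m,x\rangle}d\mu\ge q\int\frac{e^{\langle m,x\rangle}}{\pi(x)}\,d\nu\ge q\exp\Big(|m|^2-\int\log\pi\,d\nu\Big)\ge\frac{q\,e^{|m|^2}}{\pi(m)}.$$
This is (3.1) with $\xi=-\langle m,G\rangle$.

*Step 2.* In general, take finite sets $\mathbb T_n\uparrow\mathbb T$ and the corresponding $\xi_n$. Since $\|\xi_n\|^2\le4\mathcal L(b)$, a subsequence converges weakly to some $\xi$. Along it $h_{\xi_n}\to h_\xi$ pointwise, and $\|\xi\|\le\liminf\|\xi_n\|$. For fixed $k$, the probability $\mathbb P(|X(t)|\le w(t),t\in\mathbb T_k)$ is continuous in $w$. Hence (3.1) holds with $t$ restricted to $\mathbb T_k$. Let $k\to\infty$. $\square$

For part ii) we need the symmetric case. It is assembled from known tools.

**Lemma 3.1.** *There are universal constants $C_1,C_2\ge1$ with the following property. Let $\{Y(t)\}\subset\mathcal G$ be countable, $V=\operatorname{aconv}\{Y(t)\}$ and $p\ge1$.*

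*a) If $\mathbb P(\sup|Y|\le1)\ge e^{-p}$, then $\mathcal C_{C_1p}(V)\le C_2$.*

*b) If $\mathcal C_p(V)\le1$, then $\mathbb P(\sup|Y|\le C_2)\ge e^{-C_1p}$.*

**Proof.** Let $a$ be the constant in (A7) and put $C_1=2+3a/2$. Let $U=\{v\in V:\|v\|\le p^{-1/2}\}$.

For a finite subfamily, identify its span with $\mathbb R^n$, with unit ball $D$ and standard Gaussian measure $\mu$. Let $V'$ be its absolutely convex hull, $L$ the polar of $V'$, and $U'=V'\cap p^{-1/2}D$. The supremum of $|Y|$ over the subfamily is at most $y$ with probability $\mu(yL)$.

a) By (A2), $\mu(x+L)\ge e^{-3p/2}$ for $x\in\sqrt p\,D$. A maximal family of disjoint translates $x+L$ with such centres therefore shows that $\log N(\sqrt p\,D,2L)\le3p/2$. By (A7),
$$\log N(V',2ap^{-1/2}D)\le3ap/2.$$
This holds for every finite subfamily. So a maximal subset $V_*\subset V$ with mutual distances greater than $4ap^{-1/2}$ satisfies $\log|V_*|\le3ap/2$. Moreover $V\subset V_*+4aU$.

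Since $\Phi(-\sqrt{2p})\le e^{-p}$, isoperimetry gives $\mu(L+(\sqrt{2p}+y)D)\ge\Phi(y)$ for $y\ge0$. On this set, $\sup_{v\in U'}\langle v,x\rangle\le1+\sqrt2+y$. Thus $\mathbb E\sup_{v\in U}v\le3$. By (A8) there are sets $A_n$ with $|A_n|\le2^{2^n}$ and
$$\sup_{v\in U}\sum_n2^{n/2}\operatorname{dist}(v,A_n)\le C.$$
Choose $k$ with $p\le2^k<2p$ and put $V_n=V_*+4aA_{n+k}$. Then $\log|V_n|\le2^nC_1p$, and these sets show that $\mathcal C_{C_1p}(V)\le4aC\sqrt{C_1}$.

b) Choose sets $V_n$ for which the supremum in the definition of $\mathcal C_p(V)$ is below 2. The term $n=0$ gives $\log N(V',2p^{-1/2}D)\le p$. By (A7),
$$\log N(\sqrt p\,D,2aL)\le ap.\tag{3.2}$$
Let $k$ be minimal with $2^k\log2\ge p$. Apply (A8) with $A_n=\{0\}$ for $n<k$ and $A_{n+k}=V_n$ for $n\geq 0$. This gives $\mathbb E\sup_{v\in U'}v\le C$.

The polar of $U'$ lies in $L+\sqrt p\,D$. So Markov's inequality gives $\mu(2C(L+\sqrt p\,D))\ge1/2$. By (3.2), this set is covered by at most $e^{ap}$ translates of $2C(1+2a)L$. By (A1),
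$$\mu(2C(1+2a)L)\ge\tfrac12e^{-ap}\ge e^{-C_1p}.$$
The bound does not depend on the finite subfamily, which proves b). $\square$

**Proof of Theorem 2.1 ii).** Put $A=\sqrt2\,C_2$. Let $(p,\xi)$ be admissible in the definition of $\Lambda(b)$. Lemma 3.1 b) gives $\mathbb P(|X|\le Ab+h_{A\xi})\ge e^{-C_1p}$. By part i), $\mathcal L(Ab)\le(A^2/2+C_1)p$.

Conversely, let $p=1+2\mathcal L(b)<\infty$ and take $\xi,w$ from (3.1). Then $\|\xi\|^2\le2p$ and $\mathbb P(|X|\le w)\ge e^{-p}$. The latter forces $w>0$. By Lemma 3.1 a),
$$\mathcal C_{C_1p}\Big(\operatorname{aconv}\Big\{\tfrac{X(t)}{C_2w(t)}\Big\}\Big)\le1,\qquad C_2w=Ab+h_{C_2\xi}.$$
Discarding the first $k$ approximating sets shows that $\mathcal C_{2^kp'}\le\mathcal C_{p'}$ for all $p'\geq 1$. If $2^k\ge2C_2^2$, the pair $(2^kC_1p,C_2\xi)$ is therefore admissible for $Ab$. This proves ii). The last assertion of the theorem follows because $\mathcal L(0)\ge\log2$. $\square$

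**Proof of Theorem 2.2.** For the first inequality, apply Theorem 2.1 i) with $\xi=(\lambda-u)_+\xi_0$, where $h_{\xi_0}\ge1$ on $Q_T$.

For the second, assume $\mathcal L_{3T}(u)<\infty$. Take $\xi$ and $w=\sqrt2\,u+h_\xi$ from (3.1) for the box $Q_{3T}$. The function $w$ is continuous and positive on this box. Put
$$\lambda=T^{-d}\int_{[T,2T]^d}w,\qquad P_w=\mathbb P(|X|\le w\text{ on }Q_{3T}).$$

*Step 1: the capacity.* By stationarity there are $\xi_s\in\mathcal G$, continuous in $s$, with $\|\xi_s\|=\|\xi\|$ and $h_{\xi_s}=h_\xi(\cdot+s)$. The element $\bar\xi=T^{-d}\int_{Q_{2T}}\xi_s\,ds$ has norm at most $2^d\|\xi\|$. For $t\in Q_T$ we have $[T,2T]^d\subset t+Q_{2T}\subset Q_{3T}$. Hence
$$h_{\bar\xi}(t)=T^{-d}\int_{t+Q_{2T}}(w-\sqrt2\,u)\ge\lambda-2^{d+1/2}u.$$
It follows that $(\lambda-2^{d+1/2}u)_+^2\,\mathrm{Cap}_T\le4^d\|\xi\|^2$.

*Step 2: the small ball probability.* Let $\bar w$ be the $T\mathbb Z^d$-periodic extension of $w$ from $[T,2T)^d$. Every translate of $Q_T$ meets at most $2^d$ period cells. By stationarity and (A4), for every $s$,
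$$\mathbb P\big(|X(t)|\le\bar w(t+s),\ t\in Q_T\big)\ge P_w^{2^d}.$$
For a finite $F\subset Q_T$, the set of $y\in\mathbb R^F$ with $\mathbb P(|X(t)|\le y_t,t\in F)\ge P_w^{2^d}$ is closed, and it is convex by (A6). It therefore contains the average of $(\bar w(t+s))_{t\in F}$ over $s\in Q_T$, which is the constant vector $\lambda$. Hence $\varphi_T(\lambda)\le-2^d\log P_w$.

Adding the two estimates and using (3.1) proves the claim. $\square$

**Proof of Corollary 2.3.** Let $f$ be the spectral density and $E=\{|\omega|\le1/(\sqrt d\,T)\}$. The function $\int_E\cos\langle\omega,t\rangle f(\omega)\,d\omega$ equals $h_\xi(t)$ for some $\xi$ with $\|\xi\|^2=\int_Ef\asymp T^{-d-a}$. It is at least $\cos(1)\|\xi\|^2$ on $Q_T$. Thus $\mathrm{Cap}_T\le CT^{d+a}$.

If $\chi$ is a smooth probability density supported in $Q_1$, then $\int X(Tt)\chi(t)\,dt$ has variance at most $CT^{-d-a}$. The Cauchy–Schwarz inequality now gives $\mathrm{Cap}_T\asymp T^{d+a}$.

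Let $\lambda\le1\le T$. Since $\|X(t)-X(s)\|\le C|t-s|^H$, (A9) and (A4) give $\varphi_T(\lambda)\le CT^d\lambda^{-d/H}$.

For the reverse bound, sample $X$ on $\delta\mathbb Z^d$ with $\delta=\lambda^{1/H}$. The sampled field has spectral density $\delta^{-d}\sum_{j\in\mathbb Z^d} f((\omega+2\pi j)/\delta)$ on $[-\pi,\pi]^d$. Any one fixed term with $j\ne0$ shows that this is at least $\lambda^2/C$. So the sampled field is a sum of i.i.d. noise with variance of order $\lambda^2$ and an independent Gaussian field. By (A1), $\varphi_T(\lambda)\ge(T/\delta)^d/C$.

Therefore $I_T(0)\asymp\inf_{\lambda\le1}\{\lambda^2T^{d+a}+T^d\lambda^{-d/H}\}\asymp T^{d+ad/(d+2H)}$. Apply Theorem 2.2. $\square$

In the remaining proofs we put $B=-X_H$, $\eta=1-\gamma$ and $\theta=\theta(H,\gamma)$. Then
$$1-\psi_{\gamma,T}(u)=\mathbb P\big(B(t)-\gamma B(s)\ge-u-c(t-\gamma s),\ 0\le s\le t\le T\big).\tag{3.3}$$
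The process $Z(\tau)=e^{-H\tau}B(e^\tau)$ is stationary. Its correlation $r$ and spectral density $f$ are given in (A10). Every real Schwartz function $h$ can be written as $\mathbb E(\xi Z(\cdot))$ with
$$\|\xi\|^2=(2\pi)^{-2}\int|\hat h|^2/f.\tag{3.4}$$
Define
$$p(L)=\mathbb P\big(B(t)\ge\gamma B(s),\ 1\le s\le t\le e^L\big),\qquad Y(s,t)=\frac{B(t)-\gamma B(s)}{t^H-\gamma s^H},$$
$$\beta(\lambda)=\limsup_{L\to\infty}\ -L^{-1}\log\mathbb P\big(|Y(s,t)|\le\lambda,\ 1\le s\le t\le e^L\big).$$

**Lemma 3.2.** *The limit $\theta=-\lim_{L\to\infty}L^{-1}\log p(L)$ exists. For all $\lambda,a>0$,*
$$\theta\le\frac{\lambda^2}{2v_H}+\beta(\lambda),\qquad\beta(\lambda)\le-\frac1a\log\mathbb P\Big(\sup_{[0,a]}|Z|\le\frac{\eta\lambda}2\Big)<\infty.\tag{3.5}$$

**Proof.** The constraints can be negatively correlated, so Slepian's lemma does not apply. We use mixing instead.

Let $\zeta_1=\sum a_jZ(s_j)$ with $s_j\le0$, and $\zeta_2=\sum b_kZ(t_k)$ with $t_k\ge g$. The functions $P(\omega)=\sum a_je^{-i\omega s_j}$ and $Q(\omega)=\sum b_ke^{i\omega(t_k-g)}$ are bounded and analytic in the upper half-plane, and
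$$\mathbb E(\zeta_1\zeta_2)=\int e^{i\omega g}P(\omega)Q(\omega)f(\omega)\,d\omega.$$
Move the contour to $\operatorname{Im}\omega=y_0$, with $y_0$ as in (A10). The functions $P(\omega)(\omega+i)^{-1/2-H}$ and $Q(\omega)(\omega+i)^{-1/2-H}$ belong to the Hardy space $H^2$. Their $L^2$ norms on the new line are thus at most those on $\mathbb R$, which are bounded by $C\|\zeta_1\|$ and $C\|\zeta_2\|$. Hence
$$|\mathbb E(\zeta_1\zeta_2)|\le Ce^{-y_0g}\|\zeta_1\|\|\zeta_2\|.$$

For blocks of length $\ell$ separated by gaps $g$, the hypothesis of (A5) therefore holds with $q=1+2C\sum_{k\ge1}e^{-y_0kg}$. This gives $p(n(\ell+g))\le p(\ell)^{n/q}$. As $p$ is decreasing,
$$\liminf_{L\to\infty}\frac{-\log p(L)}L\ge\frac{-\log p(\ell)}{q(\ell+g)}.$$
Take the upper limit as $\ell\to\infty$, and then let $g\to\infty$. This proves existence.

Convolve $\mathbf 1_{[-1,L+1]}$ with a fixed smooth probability density supported in $[-1,1]$. The result equals 1 on $[0,L]$. By (3.4) and Fejér's theorem, it corresponds to some $\xi$ with $\|\xi\|^2\sim L/(2\pi f(0))=L/v_H$. Thus $\mathbb E(\xi B(t))=t^H$ on $[1,e^L]$. Shifting by $\lambda\xi$ in Theorem 2.1 i) gives the first bound in (3.5).

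Finally, $|Z|\le\eta\lambda/2$ on $[0,L]$ implies $|Y|\le\lambda$. The second bound follows from (A4). $\square$

**Proof of Theorem 2.4.** Take $\theta$ from Lemma 3.2. The event defining $p(L)$ implies $B\ge0$ on $[1,e^L]$, and it equals this event when $\gamma=0$. So (A12) gives $\theta\ge1-H$, with equality for $\gamma=0$. Put $n=\log(1/u)$.

*Step 1: upper bound.* Restrict (3.3) to $t_0\le s\le t\le t_1$, where $t_0=u^{1/H}$ and $t_1=\min(T,1)$. The restricted event says that $B+g$, with $g(t)=u/\eta+ct$, satisfies the constraints defining $p$ on $[t_0,t_1]$. On this interval,
$$e^{-H\tau}g(e^\tau)=\eta^{-1}e^{-H(\tau-\log t_0)}+ce^{(1-H)\tau}.$$
Each term is the restriction of a translate of a fixed Schwartz function. By (3.4), $g$ therefore agrees there with a shift whose norm is bounded in $u$. By (A3) and self-similarity,
$$\sqrt{-\log(1-\psi_{\gamma,T}(u))}\ge\sqrt{-\log p(\log(t_1/t_0))}-C=\sqrt{(\theta/H+o(1))\,n}.$$

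*Step 2: lower bound.* It suffices to consider $T=\infty$. Now take $t_0=(u/n)^{1/H}$ and $t_1=n^{1/(1-H)}$, and define
$$E=\{B(t)\ge\gamma B(s),\ t_0\le s\le t\le t_1\},\qquad F=\Big\{\sup_{[0,t_0]}|B|\le\frac u4,\ \ \sup_{t\ge t_1}\frac{|B(t)|}t\le\frac{c\eta}4\Big\}.$$
Lemma 3.2 gives $\mathbb P(E)=e^{-(\theta/H+o(1))n}$. Self-similarity and the Borell–TIS inequality give $\mathbb P(F^c)\le e^{-n^2/C}$ for large $n$. Hence $\mathbb P(E\cap F)\sim\mathbb P(E)$.

Let $\tilde t$ be the point of $[t_0,t_1]$ nearest to $t$. On $F$ we have $|B(t)-B(\tilde t)|\le(u+c\eta t)/2$. So on $E\cap F$, for all $0\le s\le t$,
$$B(t)-\gamma B(s)\ge B(\tilde t)-\gamma B(\tilde s)-u-c\eta t\ge-u-c(t-\gamma s).$$
By (3.3), this completes the proof. $\square$

**Proof of Theorem 2.5.** The upper bounds on $\theta$ come from (3.5). The lower bounds need separate arguments, because the factor 2 in Theorem 2.1 is too crude here. Throughout, $\varepsilon>0$ is small and fixed, and $o(1)$ refers to $\eta\to0$.

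*Step 1: upper bound for $H<1/2$.* The function $\lambda^2/(2v_H)+k_H(\eta\lambda/2)^{-1/H}$ is minimal at the point $\lambda_*$ given by
$$\lambda_*^2=(k_Hv_H/H)^{2H/(1+2H)}(2/\eta)^{2/(1+2H)}.$$
Its minimum is $(1+2H)\lambda_*^2/(2v_H)$, the value claimed. Note that $y:=\eta\lambda_*/2\to0$.

For $\tau\ge0$ we have $|Z(\tau)|\le|B(1)|+|B(e^\tau)-B(1)|$. By (A4),
$$\mathbb P\Big(\sup_{[0,\varepsilon]}|Z|\le y\Big)\ge\mathbb P(|B(1)|\le\varepsilon y)\ \mathbb P\Big(\sup_{[0,e^\varepsilon-1]}|B|\le(1-\varepsilon)y\Big).$$
Use (3.5) with $a=\varepsilon$ and (A11), and then let $\varepsilon\to0$. This gives $\beta(\lambda_*)\le(1+o(1))k_Hy^{-1/H}$, as required.

*Step 2: lower bound for $H<1/2$.* Put $\ell=\varepsilon\eta$ and $t_k=e^{k\ell}$. Let $O_k$ be the oscillation of $B$ on $[t_{k-1},t_k]$, divided by $t_{k-1}^H$.

On the event defining $p(N\ell)$, the running maximum $M(t)=\max_{[1,t]}B$ satisfies $0\le\gamma M\le B\le M$. With $m_k=t_k^{-H}M(t_k)$ we get
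$$O_k\le e^{H\ell}m_k-\gamma m_{k-1},\qquad 0\le m_k\le Z(k\ell)/\gamma.$$
Summing over $k$ gives
$$\sum_{k=1}^NO_k\le J:=\frac1\gamma\Big((e^{H\ell}-\gamma)\sum_{k=1}^NZ(k\ell)+Z(N\ell)\Big).$$
For $z>0$, Markov's inequality, the Cameron–Martin formula and (A1) yield
$$p(N\ell)\le\mathbb E\,e^{z\ell(J-\sum O_k)}\le e^{z^2\ell^2\operatorname{Var}(J)/2}\ \mathbb E\,e^{-z\ell\sum O_k}.\tag{3.6}$$
For the first factor,
$$\lim_{N\to\infty}\frac{\ell^2\operatorname{Var}J}{N\ell}=\frac{(e^{H\ell}-\gamma)^2}{\gamma^2}\,\ell\sum_{k\in\mathbb Z}r(k\ell)=(1+o(1))(1+H\varepsilon)^2\eta^2v_H.$$

For the second factor we condition successively on the past, as in Li and Linde (1998). Let $O$ be the oscillation on $[0,1]$ of the process $R$ in (A11). By (A11) and (A1),
$$\mathbb E\,e^{-z\ell\sum O_k}\le(\mathbb E\,e^{-xO})^N,\qquad x=z\ell(e^\ell-1)^H.$$
If $O\le w$, then $R$ lies within $w/2$ of a constant in $[-w/2,w/2]$. Discretizing this constant and using (A1) and (A11) gives $-\log\mathbb P(O\le w)\ge(k_H-o(1))(w/2)^{-1/H}$ as $w\to0$. Put
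$$\mathcal M(x)=\min_{w>0}\{xw+k_H(w/2)^{-1/H}\}=x^{1/(1+H)}\mathcal M(1).$$
Split the range $x^{H/(1+H)}O\le\mathcal M(1)$ into finitely many short intervals. The remaining range contributes at most $e^{-\mathcal M(x)}$ to $\mathbb E\,e^{-xO}$. We obtain $-\log\mathbb E\,e^{-xO}\ge(1-o(1))\mathcal M(x)$ as $x\to\infty$.

Choose $z=\lambda_*/(\eta v_H)$. Then $x\asymp\eta^{H-1/(1+2H)}$, which tends to infinity because $H<1/2$. Moreover
$$\mathcal M(x)/\ell\sim\mathcal M(z)=(1+H)\lambda_*^2/v_H,$$
the minimum being attained at $w=\eta\lambda_*$. Letting $N\to\infty$ in (3.6) gives
$$\theta\ge\Big(1+H-\tfrac12(1+H\varepsilon)^2-o(1)\Big)\frac{\lambda_*^2}{v_H}.$$
Let $\varepsilon\to0$.

*Step 3: upper bound for $H>1/2$.* Put $\delta=\eta/(1-H)$ and $\Delta=\{(s,t):1\le t\le e^\delta,\ 0\le s\le t\}$. By self-similarity and (A4),
$$\beta(\lambda)\le-\delta^{-1}\log\mathbb P\Big(\sup_\Delta|Y|\le\lambda\Big).$$
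With $x=1-s/t$ we have $1-\gamma(1-x)^H\ge\eta+\gamma Hx$. Hence
$$\|Y(s,t)\|\le\frac{\eta+\gamma x^H}{\eta+\gamma Hx}\le1+\frac{x^H}{\eta+Hx}\le1+\delta^{H-1}.$$
On $\Delta$, for small $\eta$, we also have
$$|Y(s,t)|\le|B(t)|+C\,\frac{|B(t)-B(s)|}{\delta+t-s}.$$
Extend $B$ to a two-sided fBm, move the origin to 1 and rescale time by $\delta$. This gives
$$\mathbb E\sup_\Delta|Y|\le C+C\delta^{H-1}\,\mathbb E\sup_{0\le t\le2,\ s\le t}\frac{|B(t)-B(s)|}{1+t-s}\le C\delta^{H-1}.$$
The last expectation is finite because $B(s)=o(|s|)$ almost surely.

Take $\lambda^2=2(1+\varepsilon)(2H-1)\delta^{2H-2}\log(1/\delta)$. The Borell–TIS inequality gives
$$\mathbb P\Big(\sup_\Delta|Y|>\lambda\Big)\le\delta^{(1+\varepsilon)(2H-1)+o(1)}.$$
Thus $\beta(\lambda)=o(\delta^{2H-2})$. Now apply (3.5) and let $\varepsilon\to0$.

*Step 4: lower bound for $H>1/2$.* We extract independent noise, as in the entropic repulsion argument of Bolthausen, Deuschel and Zeitouni (1995). With the same $\delta$, the stationary process
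$$U(y)=\delta^{-H}\big(e^{H\delta}Z(\delta y+\delta)-\gamma Z(\delta y)\big)$$
has spectral density $g_\delta(x)=\delta^{-1-2H}|e^{H\delta+ix}-\gamma|^2f(x/\delta)$. For $K\ge1$, the sequence $U_k=U(kK)$ has covariances $(2\pi)^{-1}\int_{-\pi}^\pi e^{ik\omega}G(\omega)\,d\omega$, where
$$G(\omega)=\frac{2\pi}K\sum_{j\in\mathbb Z}g_\delta\Big(\frac{\omega+2\pi j}K\Big)$$
is continuous.

As $\delta\to0$, $g_\delta(x)$ tends to $c_H|e^{ix}-1|^2|x|^{-1-2H}$, locally uniformly in $x\ne0$. The limit has integral 1, and $G$ is a Riemann sum with mesh $2\pi/K$. We can therefore fix $K$ so that $G\ge1-\varepsilon$ for all small $\delta$.

In $G(0)$ the terms with $j\ne0$ have a bounded sum. Since $e^{H\delta}-\gamma\sim\delta$ and $H>1/2$, the term $j=0$ dominates:
$$G(0)\sim v_H\delta^{1-2H}/K.$$

The bound $G\ge1-\varepsilon$ allows us to write, in law, $U_k=\sqrt{1-\varepsilon}\,\zeta_k+V_k$ for $0\le k<N$. Here the $\zeta_k$ are i.i.d. standard normal and independent of the centred Gaussian vector $(V_k)$. The average $\bar V$ of the $V_k$ satisfies $\limsup_NN\operatorname{Var}\bar V\le G(0)$.

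The event defining $p(NK\delta)$ implies $U_k\ge0$ for $0\le k<N$. By concavity of $\log\Phi$, for any $m>0$,
$$p(NK\delta)\le\mathbb E\,\Phi\Big(\frac{\bar V}{\sqrt{1-\varepsilon}}\Big)^N\le\mathbb P(\bar V>m)+\exp\Big(-N\Psi\Big(\frac m{\sqrt{1-\varepsilon}}\Big)\Big).$$
Consequently
$$\theta\ge\frac1{K\delta}\min\Big\{\frac{m^2}{2G(0)},\ \Psi\Big(\frac m{\sqrt{1-\varepsilon}}\Big)\Big\}.$$
Take $m^2=2(1-\varepsilon)^2(2H-1)\log(1/\delta)$. The second term in the minimum is $\delta^{(1-\varepsilon)(2H-1)+o(1)}$, which exceeds the first for small $\delta$. Hence
$$\theta\ge\big((1-\varepsilon)^2-o(1)\big)\frac{2H-1}{v_H}\,\delta^{2H-2}\log\frac1\delta.$$
Letting $\varepsilon\to0$ completes the proof. $\square$

## 4 Appendix

Besides the Gaussian isoperimetric and Borell–TIS inequalities (see Ledoux (1996)), we use the following known results. Here $X$ is a centred Gaussian field, $S$ and $S'$ are measurable symmetric convex sets of paths, and $\xi\in\mathcal G$.

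**(A1)** (Anderson.) $\mathbb P(X+g\in S)\le\mathbb P(X\in S)$ for every function $g$.

**(A2)** (Borell.) $\mathbb P(X+h_\xi\in S)\ge e^{-\|\xi\|^2/2}\,\mathbb P(X\in S)$.

**(A3)** (Cameron–Martin and Hölder; see Aurzada and Dereich (2013).) For every measurable $E$,
$$\sqrt{-\log\mathbb P(X+h_\xi\in E)}\ge\sqrt{-\log\mathbb P(X\in E)}-\|\xi\|/\sqrt2.$$

**(A4)** (Royen (2014).) $\mathbb P(X\in S\cap S')\ge\mathbb P(X\in S)\,\mathbb P(X\in S')$.

**(A5)** (Chen, Dafnis and Paouris (2015).) Let $Y_1,\dots,Y_n$ be jointly Gaussian centred vectors and $q\ge1$. Suppose that $\operatorname{Var}\sum\langle a_i,Y_i\rangle\le q\sum\operatorname{Var}\langle a_i,Y_i\rangle$ for all $a_i$. Then $\mathbb P(Y_i\in E_i\ \forall i)\le\prod\mathbb P(Y_i\in E_i)^{1/q}$ for all Borel sets $E_i$.

**(A6)** (Prékopa.) For finite $F$, the function $y\mapsto\mathbb P(|X(t)|\le y_t,t\in F)$ is log-concave on $\mathbb R^F$.

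**(A7)** (Artstein, Milman and Szarek (2004).) There is a universal $a\ge1$ such that, for every symmetric convex body $K\subset\mathbb R^n$ with polar $K^\circ$ and for the Euclidean unit ball $D$,
$$\log N(K,aD)\le a\log N(D,K^\circ),\qquad\log N(D,aK^\circ)\le a\log N(K,D).$$

**(A8)** (Majorizing measures; Talagrand (2014).) For $U\subset\mathcal G$, the quantities $\mathbb E\sup_{v\in U}v$ and $\inf\sup_{v\in U}\sum_{n\ge0}2^{n/2}\operatorname{dist}(v,A_n)$ agree up to universal factors. The infimum is over sets with $|A_0|=1$ and $|A_n|\le2^{2^n}$. The expectation is understood as the supremum over finite subsets of $U$.

**(A9)** (Talagrand; see Ledoux (1996), Chapter 7.) Suppose that $\{X(t)\}$ is covered by $O(\varepsilon^{-q})$ balls of radius $\varepsilon$ in $L^2$, for $\varepsilon\le1$. Then $-\log\mathbb P(\sup_{s,t}|X(s)-X(t)|\le\varepsilon)=O(\varepsilon^{-q})$.

**(A10)** The process $Z$ has the exponentially decaying correlation
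$$r(\tau)=\cosh(H\tau)-\tfrac12(2\sinh|\tau/2|)^{2H}=\int e^{i\omega\tau}f(\omega)\,d\omega,$$
where
$$f(\omega)=\frac{c_H}\pi\cosh(\pi\omega)\,\Gamma(-H+i\omega)\Gamma(-H-i\omega),\qquad c_H=\frac{\Gamma(2H+1)\sin\pi H}{2\pi}.$$
For $H>1/2$ this follows from $H^2r-r''=H(2H-1)(2\sinh|\tau/2|)^{2H-2}$ and the beta integral. Analytic continuation in $H$ gives the remaining values.

In particular, $f>0$ on $\mathbb R$ and $2\pi f(0)=\int r=v_H$. By Stirling's formula, $f(\omega)\sim c_H|\omega|^{-1-2H}$ as $|\omega|\to\infty$. Also $f$ is analytic with $|f(\omega)|\le C|\omega+i|^{-1-2H}$ for $0\le\operatorname{Im}\omega\le y_0:=\min(H,1-H)/2$. Finally, $c_H\int|e^{ix}-1|^2|x|^{-1-2H}dx=\operatorname{Var}B(1)=1$.

**(A11)** Let $W$ and $\kappa_H$ be the Brownian motion and the normalizing constant in the Mandelbrot–Van Ness representation of $B$. Given the past of $W$ up to time $t_0$, the process $B(t_0+\cdot)$ is a known function plus an independent copy of the $H$-self-similar process $R(t)=\kappa_H\int_0^t(t-s)^{H-1/2}dW(s)$. The limit $k_H$ exists in $(0,\infty)$ and is unchanged if $X_H$ is replaced by $R$ (Li and Linde (1998)).

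**(A12)** (Molchan (1999, 2008).) $\mathbb P(B\ge0\text{ on }[1,e^L])=e^{-(1-H+o(1))L}$ as $L\to\infty$.

## References

- Albrecher, H., Renaud, J.-F. and Zhou, X. (2008). A Lévy insurance risk process with tax. *J. Appl. Probab.* 45.
- Artstein, S., Milman, V. and Szarek, S. (2004). Duality of metric entropy. *Ann. of Math.* 159.
- Aurzada, F. and Dereich, S. (2013). Universality of the asymptotics of the one-sided exit problem for integrated processes. *Ann. Inst. H. Poincaré Probab. Statist.* 49.
- Aurzada, F. and Simon, T. (2015). Persistence probabilities and exponents. In *Lévy Matters V*. Springer.
- Bolthausen, E., Deuschel, J.-D. and Zeitouni, O. (1995). Entropic repulsion of the lattice free field. *Comm. Math. Phys.* 170.
- Chen, W.-K., Dafnis, N. and Paouris, G. (2015). Improved Hölder and reverse Hölder inequalities for Gaussian random vectors. *Adv. Math.* 280.
- Dębicki, K., Hashorva, E. and Liu, P. (2017). Extremes of γ-reflected Gaussian processes with stationary increments. *ESAIM Probab. Stat.* 21.
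- Dembo, A. and Mukherjee, S. (2017). Persistence of Gaussian processes: non-summable correlations. *Probab. Theory Related Fields* 169.
- Feldheim, N., Feldheim, O. and Mukherjee, S. (2021). Persistence and ball exponents for Gaussian stationary processes. arXiv:2112.04820.
- Feldheim, N., Feldheim, O. and Nitzan, S. (2021). Persistence of Gaussian stationary processes: a spectral perspective. *Ann. Probab.* 49.
- Hashorva, E., Ji, L. and Piterbarg, V. I. (2013). On the supremum of γ-reflected processes with fractional Brownian motion as input. *Stochastic Process. Appl.* 123.
- Kuelbs, J. and Li, W. V. (1993). Metric entropy and the small ball problem for Gaussian measures. *J. Funct. Anal.* 116.
- Ledoux, M. (1996). Isoperimetry and Gaussian analysis. *Lecture Notes in Math.* 1648. Springer.
- Li, W. V. and Linde, W. (1998). Existence of small ball constants for fractional Brownian motions. *C. R. Acad. Sci. Paris* 326.
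- Li, W. V. and Shao, Q.-M. (2004). Lower tail probabilities for Gaussian processes. *Ann. Probab.* 32.
- Milman, V. and Pajor, A. (2000). Entropy and asymptotic geometry of non-symmetric convex bodies. *Adv. Math.* 152.
- Molchan, G. (1999). Maximum of a fractional Brownian motion: probabilities of small values. *Comm. Math. Phys.* 205.
- Molchan, G. (2008). Unilateral small deviations of processes related to the fractional Brownian motion. *Stochastic Process. Appl.* 118.
- Mönch, C. (2026). Local structure at the maximum and sharp persistence asymptotics of rough fractional Brownian motion. arXiv:2607.21374.
- Nakamura, S. and Tsuji, H. (2025). The Gaussian correlation inequality for centered convex sets and the case of equality. Preprint.
- Royen, T. (2014). A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions. *Far East J. Theor. Stat.* 48.
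- Slepian, D. (1962). The one-sided barrier problem for Gaussian noise. *Bell System Tech. J.* 41.
- Talagrand, M. (2014). *Upper and Lower Bounds for Stochastic Processes*. Springer.
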